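\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\f}{{\bf f}}
\newcommand{\F}{{\bf F}}
\newcommand{\G}{{\bf G}}
\newcommand{\s}{{\bf s}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title[Soliton Resolution in the Energy Space]{Soliton Resolution for the Toda and Kac--van Moerbeke Lattices in the Energy Space}
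\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite energy solution of the Toda lattice splits into solitons and a linear wave with a slowly modulated phase, up to an error which tends to zero in the energy norm. No weighted decay, smallness, or spectral assumption is made. Each discrete eigenvalue of the Lax operator produces one soliton, and the Fourier modulus of the linear wave is determined by the transmission coefficient. The same holds for the Kac--van Moerbeke lattice, whose Lax operator is the one-dimensional discrete Dirac operator.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Toda lattice
\[
\ddot q_n=\E^{q_{n-1}-q_n}-\E^{q_n-q_{n+1}},\qquad n\in\Z.
\]
In terms of the real sequence $w_{2n}=-\dot q_n$, $w_{2n+1}=q_n-q_{n+1}$ it reads
\begin{equation}\label{Toda}
\dot w_{2n}=\E^{w_{2n+1}}-\E^{w_{2n-1}},\qquad \dot w_{2n+1}=w_{2n+2}-w_{2n}.
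\end{equation}
Our only assumption is that the energy
\[
\cE(w)=\sum_{n\in\Z}e_n,\qquad e_n=\tfrac12w_{2n}^2+\E^{w_{2n+1}}-1-w_{2n+1},
\]
is finite, that is, $w\in\ell^2=\ell^2(\Z)$. The energy is conserved and controls the $\ell^2$ norm, so the solution is global. The Lax operator of \eqref{Toda} is the Jacobi operator \cite{Fl,tjac}
\[
(J\psi)_n=a_n\psi_{n+1}+b_n\psi_n+a_{n-1}\psi_{n-1},\qquad a_n=\E^{w_{2n+1}/2},\quad b_n=w_{2n}.
\]

The essential spectrum of $J$ is $[-2,2]$. Outside this interval there are finitely or infinitely many simple eigenvalues $\lambda_l=\pm2\cosh\kappa_l$, $\kappa_l>0$. Let $J_+$ and $J_-$ be the restrictions of $J$ to $n\ge1$ and $n\le0$. For $|z|<1$ let $m_\pm(z)$ be the diagonal entry of $(z+z^{-1}-J_\pm)^{-1}$ at the site $1$, respectively $0$. Using the boundary values at $z=\E^{\I\theta}$, we define $\nu\ge0$ and $\rho\ge 0$ by
\begin{equation}\label{nu}
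\E^{-2\pi\nu(\theta)}=\frac{4a_0^2\im m_+\im m_-}{|1-a_0^2m_+m_-|^2},\qquad
\rho(\theta)=2\sin\theta\sqrt{2\pi\nu(\theta)},\qquad 0<\theta<\pi.
\end{equation}
For rapidly decaying $w$, the fraction is the squared modulus of the usual transmission coefficient. Neither $\nu$ nor the $\lambda_l$ depend on time.

To $\lambda=\pm2\cosh\kappa$ and $x\in\R$ there corresponds the soliton $\s(\lambda,x)$,
\begin{equation}\label{sol}
s_{2n}=\frac{\pm\sinh^2\kappa}{\cosh\kappa(n-x)\cosh\kappa(n-1-x)},\qquad
s_{2n+1}=\log\Big(1+\frac{\sinh^2\kappa}{\cosh^2\kappa(n-x)}\Big).
\end{equation}
It solves \eqref{Toda} if $x$ moves with the velocity $c(\lambda)=\mp\kappa^{-1}\sinh\kappa$. The linearization of \eqref{Toda} at zero is $\dot w_j=w_{j+1}-w_{j-1}$. Its flow $U_0(t)$ multiplies $\hat w(\theta)=\sum_jw_j\E^{\I j\theta}$ by $\E^{-2\I t\sin\theta}$.
\smallskip

Our main result (Theorem~\ref{main}) is that {\it every} solution of finite energy satisfies
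\begin{equation}\label{res}
\Big\Vert w(t)-\sum_{l\le N(t)}\s(\lambda_l,x_l(t))-U_0(t)v(t)\Big\Vert_{\ell^2}\to0,\qquad t\to\infty,
\end{equation}
for suitable positions $x_l(t)$ and a real profile $v(t)$. Here $N(t)$ is the number of eigenvalues $\lambda_l$ if this number is finite, and otherwise $N(t)\to\infty$ sufficiently slowly. The positions and the profile obey
\begin{equation}\label{res2}
x_l(t)=c(\lambda_l)t+o(\sqrt t),\qquad |\hat v(t,\theta)|=\rho(|\theta|),\qquad
\sum_{|j|\ge\delta\sqrt t}v_j(t)^2\to0\quad\text{for all }\delta>0.
\end{equation}
Thus only the phase of $\hat v$ depends on time, and it varies slowly on the scale $t^{-1/2}$ of stationary phase. We also find how the radiated energy is distributed in space: for $-1\le c'<c''\le1$,
\begin{equation}\label{dist}
\sum_{c't\le n\le c''t}e_n(t)\to4\int_{c'\le-\cos\theta\le c''}\nu(\theta)\sin^2\theta\,d\theta,\qquad
\max_{|n|\le t}e_n(t)\to0.
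\end{equation}
In particular, $\Vert w(t)\Vert_{\ell^\infty}\to0$ if and only if $J$ has no spectrum outside $[-2,2]$.
\smallskip

Our second result (Theorem~\ref{KvMthm}) is the same decomposition for the Kac--van Moerbeke lattice
\begin{equation}\label{KvM}
\dot u_j=\E^{u_{j+1}}-\E^{u_{j-1}},\qquad u\in\ell^2.
\end{equation}
This is the isospectral flow of the discrete Dirac operator $(\D\psi)_j=\E^{u_j/2}\psi_{j+1}+\E^{u_{j-1}/2}\psi_{j-1}$, whose two spinor components live on the even and on the odd sites \cite{GHSZ}.
\smallskip

Our starting point is the paper \cite{KT} of Kopylova and Teschl. Up to signs and a mass term, they study $\D$ with $u$ supported on every second site. They show that a finite first moment of the potential puts the scattering coefficients in the Wiener algebra, and they derive linear dispersive decay from this. The first moment is also the standard hypothesis for solving \eqref{Toda} and \eqref{KvM} by the Gelfand--Levitan--Marchenko equations \cite{tjac}. We ask what survives of dispersion for these nonlinear flows when all moment conditions are dropped.

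Long-time asymptotics for the Toda lattice were obtained by Novokshenov and Habibullin \cite{NH}, Kamvissis \cite{Ka}, and Kr\"uger and Teschl \cite{KrT1,KrT2}. These results are pointwise and more explicit than ours, but they require weighted decay of the data and exclude the transition regions $n/t\approx\pm1$. Weighted spaces are also used in the results of \cite{DZ2,BJM} for the cubic Schr\"odinger equation. In the energy space, Mizumachi \cite{Mi} proved the asymptotic stability of lattice solitons; see \cite{BHW} for Toda multisolitons in weighted norms. Soliton resolution in a critical space has recently been announced for the Calogero--Moser derivative equation \cite{TZ}. We know of no earlier result of the type \eqref{res} for general finite energy solutions of \eqref{Toda} or \eqref{KvM}. The difficulty is that for $w\in\ell^2$ the reflection coefficient is merely measurable and need not stay away from modulus one, $J$ may have embedded singular spectrum, and the scattering data need not determine $J$ \cite{VY}. So there is no well-posed Riemann--Hilbert problem to which the method of Deift and Zhou \cite{DZ} could be applied.

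The proof avoids the inverse problem. The sum rule of Killip and Simon \cite{KS,DKS} writes the energy as a sum over the eigenvalues plus an integral of $\nu$. Hence it suffices to locate each of these portions of energy in the solution, since nothing is then left for a remainder. This principle is familiar from Szeg\H o asymptotics \cite{PY} and from the variational theory of multisolitons \cite{KV}. The eigenvalues are located by means of their eigenvectors. To locate the integral, we use Jost solutions renormalized in the spirit of \cite{DS}. An almost monotone flux, related to the entropy function of \cite{BD}, gives them a harmonic majorant uniformly in $n$ and $t$. We then magnify the problem by $\sqrt t$ around a Lebesgue point of the scattering coefficients. (For the linear evolution of Jacobi matrices in the Szeg\H o class, this scale is used in \cite{DY}.) The majorant gives compactness, and a Liouville argument shows that every limit is the parabolic cylinder model of \cite{Its,DZ}. Its amplitude accounts for exactly the required energy.

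We obtain no rate of convergence, and we do not compute the phase of $\hat v(t)$. Even for rapidly decaying data this phase contains a term proportional to $\nu(\theta)\log t$, see \cite{KrT2}.

\section{Conserved quantities}

Throughout, $C$ denotes positive constants which may depend on the energy, but not on $n$ and $t$. Set $\eps_n=|w_{2n}|+|w_{2n+1}|$. Then
\[
C^{-1}\eps_n^2\le e_n\le C\eps_n^2,\qquad \sum_n\eps_n^2\le C,\qquad C^{-1}\le a_n\le C.
\]
Equation \eqref{Toda} is equivalent to $\dot J=PJ-JP$, where $(P\psi)_n=\frac12(a_n\psi_{n+1}-a_{n-1}\psi_{n-1})$ is bounded and skew-adjoint. In particular, the operators $J(t)$ are unitarily equivalent. Abbreviate
\[
\cE_\kappa=\sinh2\kappa-2\kappa,\qquad \cE_{ac}=4\int_0^\pi\nu(\theta)\sin^2\theta\,d\theta=\frac1{2\pi}\int_0^\pi\rho(\theta)^2d\theta.
\]

\begin{lemma}\label{sumrule}
Let $w\in\ell^2$. Then $\cE(w)=\cE_{ac}+\sum_l\cE_{\kappa_l}$.
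\end{lemma}

\begin{proof}
Pair the sites $n$ and $1-n$ for $n\ge1$. Then $J$ becomes a half-line block Jacobi matrix with off-diagonal blocks ${\mathcal A}_n=\diag(a_n,a_{-n})$ and diagonal blocks ${\mathcal B}_n=\diag(b_n,b_{1-n})$, except that ${\mathcal B}_1$ also has the off-diagonal entries $a_0$. Let $M(z)$ be the first diagonal block of $(z+z^{-1}-J)^{-1}$. The matrix $P_2$ sum rule \cite[Section 4]{DKS} states that
\[
\frac1\pi\int_0^\pi\log\Big(\frac{\sin^2\theta}{\det\im M(\E^{\I\theta})}\Big)\sin^2\theta\,d\theta+\frac12\sum_l\cE_{\kappa_l}
=\sum_{n\ge1}\tr\Big(\frac{{\mathcal B}_n^2}4+\frac{{\mathcal A}_n^2-1-\log{\mathcal A}_n^2}2\Big).
\]
The matrix $M^{-1}$ has the diagonal entries $1/m_\pm$ and the off-diagonal entries $-a_0$. Hence $\det\im M=\E^{-2\pi\nu}/(4a_0^2)$. Since $\int_0^\pi\log(4\sin^2\theta)\sin^2\theta\,d\theta=\pi/2$, the left-hand side equals $\frac12(1+\log a_0^2+\cE_{ac}+\sum_l\cE_{\kappa_l})$. The right-hand side equals $\frac12(1+\log a_0^2+\cE(w))$.
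\end{proof}

\begin{lemma}\label{var}
Let $w\in\ell^2$ and let $\lambda=\pm2\cosh\kappa$ be an eigenvalue of $J$. Then $\cE(w)\ge\cE_\kappa$, with equality only if $w=\s(\lambda,x)$ for some $x\in\R$.
\end{lemma}

\begin{proof}
The inequality follows from Lemma~\ref{sumrule}. In the case of equality, $\nu=0$ and there is no other eigenvalue outside $[-2,2]$. Let $\varphi$ be the real normalized eigenvector, which decays exponentially. If $w'\in\ell^2$ and $\langle\varphi,J(w')\varphi\rangle=\lambda$, then $J(w')$ has an eigenvalue of modulus at least $|\lambda|$, and so $\cE(w')\ge\cE(w)$. The Lagrange multiplier rule gives
\[
b_n=\mu\varphi_n^2,\qquad a_n^2-1=\mu a_n\varphi_n\varphi_{n+1}
\]
for some $\mu\in\R$. Thus $w$ decays exponentially. Such an operator is determined by its reflection coefficient, eigenvalues, and norming constants \cite[Chapter 10]{tjac}. For zero reflection coefficient and a single eigenvalue the result is \eqref{sol}, see \cite{tjac,KrT2}.
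\end{proof}

As $w$ need not be summable, we have to control its partial sums. Define $p_j(t)$ by
\[
p_0(0)=p_1(0)=0,\quad p_{j+1}(0)-p_{j-1}(0)=w_j(0),\qquad \dot p_{2n}=w_{2n},\quad \dot p_{2n+1}=\E^{w_{2n+1}}-1.
\]
By \eqref{Toda}, $p_{j+1}-p_{j-1}=w_j$ for all times. Consequently,
\begin{equation}\label{p1}
\dot p_j=p_{j+1}-p_{j-1}+O(w_j^2),\qquad |p_j-p_{j'}|\le C|j-j'|^{1/2}\quad\text{for even } j-j'.
\end{equation}
Moreover, $p_j(0)=o(|j|^{1/2})$ and $p_j(t)-p_j(0)\to0$ as $|j|\to\infty$ for fixed $t$.

\begin{lemma}\label{prim}
For every $C_0>0$ we have $\max_{|j|\le C_0t}|p_j(t)|=o(\sqrt t)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $|j_0|\le C_0t$ and $h=t^{3/4}$. Take $\chi\in C_c^\infty(\R)$ with $\int\chi=1$ and put
\[
g_j(\tau)=(\pm1)^{j-j_0}h^{-1}\chi\big((j-j_0\pm2(\tau-t))/h\big),\qquad0\le\tau\le t.
\]
Then $\dot g_j+g_{j-1}-g_{j+1}=O(h^{-4})$. Only $O(h)$ indices contribute, and for them $p_j(\tau)=O(t)$ because $\dot p_j$ is bounded. By \eqref{p1}, the derivative of $\sum_jg_j(\tau)p_j(\tau)$ is $O(th^{-3}+h^{-1})$, so this sum changes by $O(t^{1/4})$ on $[0,t]$. At $\tau=0$ it is $o(\sqrt t)$. At $\tau=t$ it equals $\frac12(p_{j_0}\pm p_{j_0+1})+O(h^{1/2})$, again by \eqref{p1}. Now add the results for the two signs.
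\end{proof}

\section{Jost solutions}

Let $z=\E^{\I\theta}$ and $\lambda=z+z^{-1}$. For an analytic function $g$ write $g^\#(\theta)=\overline{g(\bar\theta)}$. We describe a solution of $J\psi=\lambda\psi$ by the vectors $\f_n=(f_n^1,f_n^2)$ defined through
\[
(\psi_n,\,a_{n-1}\psi_{n-1})=f_n^1\,(1,z^{-1})+f_n^2\,(1,z).
\]
A direct calculation gives
\begin{equation}\label{transfer}
\f_{n+1}=\begin{pmatrix}\alpha_n&\beta_n^\#\\ \beta_n&\alpha_n^\#\end{pmatrix}\f_n,\qquad
\alpha_n=\frac{z^2-b_nz-a_n^2}{a_n(z-z^{-1})},\qquad \beta_n=\frac{a_n^2-1+b_nz^{-1}}{a_n(z-z^{-1})},
\end{equation}
and the determinant of this matrix is one. Introduce the phase
\begin{equation}\label{Phi}
\Phi_n(\theta,t)=n\theta+t\sin\theta+\Delta_n(\theta,t),\qquad \Delta_n=\frac{p_{2n-1}+p_{2n}\cos\theta}{2\sin\theta},
\end{equation}
with the increments
\[
\phi_n=\Phi_{n+1}-\Phi_n=\theta+\frac{w_{2n}+w_{2n+1}\cos\theta}{2\sin\theta}.
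\]
It absorbs the first order part of $\alpha_n$. Namely, locally uniformly in $\theta\notin\pi\Z$,
\begin{equation}\label{AB}
A_n:=\E^{-\I\phi_n}\alpha_n=1+O(\eps_n^2),\qquad
B_n:=\E^{-\I\phi_n}\beta_n=O(\eps_n),\qquad z\beta_n=\frac{w_{2n}+zw_{2n+1}}{2\I\sin\theta}+O(\eps_n^2).
\end{equation}
For $\f_n=\E^{\I\Phi_n}(Y_n,X_n)$, equation \eqref{transfer} becomes
\begin{equation}\label{YX}
Y_{n+1}=A_nY_n+B_n^\#X_n',\qquad X_{n+1}=B_nY_n+A_n^\#X_n',\qquad X_n'=\E^{-2\I\phi_n}X_n,
\end{equation}
where $A_nA_n^\#-B_nB_n^\#=1$. If we run \eqref{transfer} backwards and interchange the two components, we get a system of the same form with $-\beta_n^\#$ in place of $\beta_n$. For this reason we give the proofs for the right half-line only.

\begin{proposition}\label{Jost}
Let $\im\theta>0$ and $0\le\re\theta\le\pi$. Then $J(t)\psi=\lambda\psi$ has unique solutions $\psi^\pm$ with
\[
\E^{-\I\Phi_n}\f_n^+\to(1,0),\quad n\to+\infty,\qquad \E^{\I\Phi_n}\f_n^-\to(0,1),\quad n\to-\infty.
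\]
They are square summable near $\pm\infty$, analytic in $\theta$, and satisfy
\begin{equation}\label{Jost-est}
\dot\psi^\pm=P\psi^\pm,\qquad |\f_n^\pm|\le C(\theta)|\E^{\pm\I\Phi_n}|.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step i)} Since $\lambda\notin[-2,2]$, there is a solution $\psi$ which is square summable near $+\infty$, and it is unique up to a factor. For large $n$, the ratio $\psi_n/(a_{n-1}\psi_{n-1})$ is the first diagonal entry of $(\lambda-J|_{[n,\infty)})^{-1}$. It therefore tends to the free value $z$, uniformly for $t$ in bounded intervals. Hence $r_n=f_n^2/f_n^1\to0$. By \eqref{transfer},
\begin{equation}\label{Ric}
r_n=\frac{\alpha_nr_{n+1}-\beta_n}{\alpha_n^\#-\beta_n^\#r_{n+1}}=z^2r_{n+1}+O(\eps_n)
\end{equation}
for large $n$, so $r_n$ is square summable near $+\infty$. Then the product of the factors $Y_{n+1}/Y_n=1+O(\eps_n^2+\eps_n|r_n|)$ converges, locally uniformly in $\theta$, and we can normalize $\psi$ by $Y_n\to1$. Uniqueness holds because $\Delta_n=O(\sqrt n)$ makes any solution with the stated asymptotics square summable near $+\infty$.
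\smallskip\\
{\it Step ii)} Let $N_n=|Y_n|^2+|X_n|^2$. We invert \eqref{YX} and use $|\E^{\I\phi_n}|=|z|(1+O(\eps_n))$ to obtain
\[
N_n\le(1+C\eps_n^2)N_{n+1}-(1-|z|^4)|X_{n+1}|^2+C\eps_n|X_{n+1}|N_{n+1}^{1/2}\le(1+C(\theta)\eps_n^2)N_{n+1}.
\]
Since $N_n\to1$, the bound in \eqref{Jost-est} follows.
\smallskip\\
{\it Step iii)} Solve $\dot\psi=P\psi$, $\psi(0)=\psi^+(0)$, in the space $\ell^2$ with the weight $\min(1,\E^{Cn})$, $C$ large, on which $J$ and $P$ are bounded. The Lax equation gives $J(t)\psi(t)=\lambda\psi(t)$. Thus $\psi(t)$ is a nonzero multiple of $\psi^+(t)$. By Step i), $\dot\psi_n/\psi_n\to(z-z^{-1})/2=\I\sin\theta$ as $n\to+\infty$, locally uniformly in $t$. Hence $\psi_n(t)/\psi_n(0)\to\E^{\I t\sin\theta}$. The ratio $\psi_n^+(t)/\psi_n^+(0)$ has the same limit, because $\Delta_n(t)-\Delta_n(0)\to0$. Therefore $\psi(t)=\psi^+(t)$.
\end{proof}

Combining $\dot\psi=P\psi$ with $J\psi=\lambda\psi$, we find
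\begin{equation}\label{time}
\frac d{dt}\begin{pmatrix}\psi_0\\a_{-1}\psi_{-1}\end{pmatrix}
=\begin{pmatrix}(\lambda-b_0)/2&-1\\a_{-1}^2&-(\lambda-b_0)/2\end{pmatrix}\begin{pmatrix}\psi_0\\a_{-1}\psi_{-1}\end{pmatrix}.
\end{equation}
This matrix has trace zero. So the transmission coefficient
\[
T(\theta)=1/\det(\f_n^+,\f_n^-),\qquad 0<\re\theta<\pi,\quad\im\theta>0,
\]
depends neither on $n$ nor on $t$. The determinant is nonzero since $\lambda$ is not real.

\section{The scattering relation}

Fix a compact interval $I\subset(0,\pi)$ and let $\Pi=\{\theta:\re\theta\in I,\ 0<\im\theta\le1\}$. In this section $\eta=\im\theta$, and constants may depend on $I$. On $\Pi$ we have $\im\lambda<0$, and $|\im\lambda|$ is comparable to $\eta$. Write
\[
\f_n^+=\E^{\I\Phi_n}Y_n^+(1,r_n^+),\qquad \f_n^-=\E^{-\I\Phi_n}Y_n^-(r_n^-,1),
\]
so that $1/T=Y_n^+Y_n^-(1-r_n^+r_n^-)$. With $\cR=(J-\lambda)^{-1}$, define the positive harmonic function
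\[
h_n(\theta)=-\im\big(\cR_{n,n}+\cR_{n-1,n-1}\big).
\]
The next proposition replaces all regularity of the scattering data. Its constants are uniform up to the real axis and in time.

\begin{proposition}\label{unif}
For $\theta\in\Pi$ the following estimates hold:
\begin{gather}\label{r-est}
|r_n^\pm|\le1+C\eta,\qquad |r_n^\pm|\le C\sum_{m\in\Z}\E^{-2\eta|m-n|}\eps_m,\\
\label{Y-est}
|Y_n^\pm|\ge C^{-1},\\
\label{h-est}
|TY_n^\pm|^2\le Ch_n,\qquad h_n\le C|1-r_n^+r_n^-|^{-1}.
\end{gather}
\end{proposition}

\begin{proof}
{\it Step i)} Green's formula gives
\[
\im\big(\overline{\psi_n^+}\,a_{n-1}\psi_{n-1}^+\big)=\im\lambda\sum_{m\ge n}|\psi_m^+|^2<0.
\]
Hence $\mu=a_{n-1}\psi_{n-1}^+/\psi_n^+$ lies in the lower half-plane, while $\im z\ge C^{-1}$. In particular, $f_n^1=\psi_n^+(z-\mu)/(z-z^{-1})\ne0$ and $r_n^+=(z^{-1}-\mu)/(\mu-z)$. Since $|\mu-\bar z|\le|\mu-z|$ and $z^{-1}-\bar z=O(\eta)$, the first bound in \eqref{r-est} follows. For $\psi^-$ the ratio $\mu$ lies in the upper half-plane and $r_n^-=(\mu-z)/(z^{-1}-\mu)$, with the same result. As $r_n^+$ is bounded, \eqref{Ric} holds for all $n$: it follows from \eqref{AB} if $\eps_n$ is small and is trivial otherwise. Iteration gives the second bound.
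\smallskip\\
{\it Step ii)} Let $Y_n=Y_n^+$ and $X_n=r_n^+Y_n^+$. By Step i) we can fix $C_1$ such that
\[
Z_n:=(1+C_1\eta)|Y_n|^2-|X_n|^2\ge\eta|Y_n|^2.
\]
From \eqref{YX}, omitting the index $n$ on the right,
\[
|Y_{n+1}|^2-|X_{n+1}|^2=(|A|^2-|B|^2)|Y|^2-(|A^\#|^2-|B^\#|^2)|X'|^2+2\re\big[(\bar AB^\#-\bar BA^\#)\bar YX'\big].
\]
For real $\theta$ the three coefficients in parentheses are $1$, $1$, and $0$. By \eqref{AB} and Cauchy's estimates, on $\Pi$ they are $1+O(\eta\eps_n^2)$, $1+O(\eta\eps_n^2)$, and $O(\eta\eps_n)$. Furthermore, $\im\phi_n=\eta+O(\eta\eps_n)$, so that
\[
|X_n'|^2\ge(1+4\eta-C\eta\eps_n)|X_n|^2.
\]
We also have $|X_n|\le C|Y_n|$ and $|Y_{n+1}|^2-|Y_n|^2\le C(\eps_n^2|Y_n|^2+\eps_n|X_n||Y_n|)$. Altogether,
\[
Z_{n+1}-Z_n\le-4\eta|X_n|^2+C\eta\big(\eps_n^2|Y_n|^2+\eps_n|X_n||Y_n|\big)\le C\eta\eps_n^2|Y_n|^2\le C\eps_n^2Z_n.
\]
Since $Z_n\to1+C_1\eta$ as $n\to+\infty$, we conclude that
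\begin{equation}\label{flux}
|Y_n^+|^2\Big(1-\frac{|r_n^+|^2}{1+C_1\eta}\Big)\ge\exp\Big(-C\sum_{m\ge n}\eps_m^2\Big).
\end{equation}
This implies \eqref{Y-est}.
\smallskip\\
{\it Step iii)} For $m\ge m'$ we have $\cR_{m,m'}=\cR_{m',m}=\psi_m^+\psi_{m'}^-/W$, where the Wronskian satisfies $|W|=2|\sin\theta|/|T|$. Thus $h_n\le C|TY_n^+Y_n^-|$, which is the second bound in \eqref{h-est}. On the other hand,
\[
h_n=|\im\lambda|\sum_m\big(|\cR_{m,n}|^2+|\cR_{m,n-1}|^2\big)
\ge C^{-1}\eta|T|^2|\f_n^-|^2\sum_{m>n}|\f_m^+|^2.
\]
By \eqref{Y-est} and $|\im\phi_m|\le C\eta$, the last sum is at least $C^{-1}\eta^{-1}|\E^{\I\Phi_n}|^2$. Hence $h_n\ge C^{-1}|TY_n^-|^2$. The terms with $m<n$ give the bound for $TY_n^+$.
\end{proof}

The functions $r_n^\pm$ and $1/Y_n^\pm$ are bounded and analytic on $\Pi$, and $I$ is arbitrary. So $\f_n^\pm$ has nontangential boundary values almost everywhere on $(0,\pi)$. For real $\theta$, complex conjugation of solutions corresponds to $\cC(f^1,f^2)=(\overline{f^2},\overline{f^1})$.

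\begin{lemma}\label{scat}
There is a function $R$, independent of $n$ and $t$, such that almost everywhere on $(0,\pi)$
\begin{equation}\label{scat-rel}
T\f_n^-=\cC\f_n^++R\f_n^+,\qquad |T|^2+|R|^2=1,\qquad |T|=\E^{-\pi\nu}>0.
\end{equation}
\end{lemma}

\begin{proof}
For real $\theta$ the flux $|f_n^1|^2-|f_n^2|^2$ of a solution does not depend on $n$. By \eqref{flux}, $|1/Y_n^+|\le1+o(1)$ uniformly on $\Pi$ as $n\to+\infty$, and $1/Y_n^+\to1$ at interior points. Integrating $1/Y_n^+$ against harmonic measure, we see that $1/Y_n^+\to1$ in measure on $I$. Then $r_n^+\to0$ in measure by \eqref{flux}. Hence the flux of $\f^+$ is $1$. Similarly, the flux of $\f^-$ is $-1$.

Thus $\f^+$ and $\cC\f^+$ form a basis with determinant one. Expanding $\f^-$ in this basis gives the first relation, and its flux gives the second. The coefficients do not depend on $t$, since \eqref{time} passes to the boundary and is real there. Finally, $m_+=\psi_1^+/(a_0\psi_0^+)$ and $m_-=\psi_0^-/(a_0\psi_1^-)$. The values of the fluxes mean that
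\[
a_0^2|\psi_0^+|^2\im m_+=a_0^2|\psi_1^-|^2\im m_-=\sin\theta.
\]
Together with $|W|=a_0|\psi_0^+\psi_1^-||1-a_0^2m_+m_-|$, this shows that the fraction in \eqref{nu} equals $4\sin^2\theta/|W|^2=|T|^2$.
\end{proof}

\section{The local limit}

The phase $n\theta+t\sin\theta$ is stationary at $\theta$ if $n=-t\cos\theta$. Put
\[
n_t(\theta)=\lfloor-t\cos\theta\rfloor,\qquad M_t(\theta)=\sup_{L\ge1}\frac tL\sum_{|n-n_t(\theta)|\le L}\eps_n(t)^2.
\]
The Hardy--Littlewood maximal inequality gives
\begin{equation}\label{HL}
\int_{\{M_t>K\}}\sin\theta\,d\theta\le C/K.
\end{equation}
We call $\theta_0\in(0,\pi)\setminus\{\pi/2\}$ {\it regular} if it is a Lebesgue point of $T$ and $R$ at which the last two relations in \eqref{scat-rel} hold. Almost every point is regular.

In this section we fix a regular $\theta_0$ and a sequence $t=t_k\to\infty$ such that $M_{t_k}(\theta_0)\le K$. Constants may depend on $\theta_0$ and $K$. We abbreviate $s=\sin\theta_0$, $\nu_0=\nu(\theta_0)$, $T_0=T(\theta_0)$, $R_0=R(\theta_0)$, and use the local variables $y\in\R$ and $\zeta\in\C$ given by
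\[
n=n_t(\theta_0)+\lfloor y\sqrt t\rfloor,\qquad\theta=\theta_0+\zeta/\sqrt t.
\]
Define
\[
{\bf w}_k(y)=\sqrt t\,(w_{2n},w_{2n+1}),\qquad
V_k(y)=\sqrt t\;\frac{w_{2n}+\E^{\I\theta_0}w_{2n+1}}{2\I s}\,\E^{2\I\Phi_n(\theta_0)}.
\]
The bound on $M_t$ implies
\begin{equation}\label{loc}
\int_{-L}^L|{\bf w}_k(y)|^2dy\le CL,\qquad L\ge1.
\end{equation}

\begin{proposition}\label{local}
Along a subsequence, $V_k$ converges weakly in $L^2_{loc}(\R)$ to $V(y)=V_0\E^{-\I y^2/s}$, where $V_0$ is a constant with $|V_0|^2=2\nu_0/s$.
\end{proposition}

\begin{proof}
By \eqref{loc} we may assume that $V_k$ has a weak limit $V$. Put
\[
\F_k^\pm(y,\zeta)=\diag\big(\E^{-\I\Phi_n(\theta_0)},\E^{\I\Phi_n(\theta_0)}\big)\f_n^\pm(\theta),\qquad
\Theta_k(y,\zeta)=\Phi_n(\theta)-\Phi_n(\theta_0).
\]
By \eqref{Phi} and Lemma~\ref{prim}, locally uniformly in $(y,\zeta)$,
\begin{equation}\label{Theta}
\Theta_k\to\Theta:=y\zeta-\frac{s\zeta^2}2=\frac{y^2}{2s}-\frac{\omega^2}4,\qquad\omega:=\sqrt{2s}\,\Big(\zeta-\frac ys\Big).
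\end{equation}
{\it Step i)} By \eqref{transfer} and \eqref{AB}, the passage from $n$ to $n+1$ multiplies $\F_k^\pm$ by
\[
1+\frac1{\sqrt t}\begin{pmatrix}\I\zeta&\overline{V_k}\\V_k&-\I\zeta\end{pmatrix}+O(t^{-1}+\eps_n^2).
\]
On a bounded interval of $y$ the errors add up to $O(t^{-1/2})$. The products of these matrices are therefore bounded and asymptotically equicontinuous in $y$. By the weak convergence of $V_k$, they converge locally uniformly to the fundamental matrix of
\begin{equation}\label{Dirac}
\partial_y\F=\begin{pmatrix}\I\zeta&\overline V\\V&-\I\zeta\end{pmatrix}\F.
\end{equation}
{\it Step ii)} Fix $y$. By \eqref{r-est}, \eqref{loc}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{rsmall}
|r_n^\pm(\theta_0+\I\Lambda/\sqrt t)|\le C(y)\Lambda^{-1/2},\qquad1\le\Lambda\le\sqrt t.
\end{equation}
Hence, by \eqref{h-est}, the positive harmonic functions $\zeta\mapsto h_n(\theta)$ are bounded at $\zeta=\I\Lambda$ for a fixed large $\Lambda$. Their domains exhaust the upper half-plane $\C_+$, and by Harnack's theorem a subsequence converges there. By Proposition~\ref{unif}, up to a constant factor they majorize the squared moduli of
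\[
T\E^{-\I\Theta_k}\F_k^+,\qquad T\E^{\I\Theta_k}\F_k^-,\qquad T.
\]
So these three analytic functions of $\zeta$ are bounded in the Hardy space $H^2$ of each half-disc $\{|\zeta|<L\}\cap\C_+$. Along a subsequence they converge locally uniformly in $\C_+$, and their boundary values converge weakly in $L^2_{loc}(\R)$ to those of the limits. The limits belong to the space ${\mathcal H}^2$ of analytic functions on $\C_+$ whose squared modulus has a harmonic majorant. This is the usual Hardy space of the disc, transplanted by a conformal map.

Since $\theta_0$ is a Lebesgue point, the boundary values of $T(\theta)$ and $R(\theta)$ converge to $T_0$ and $R_0$ boundedly and locally in measure. In particular, the limit of $T(\theta)$ in $\C_+$ is the constant $T_0\ne0$. Hence $\F_k^\pm(y,\cdot)$ converges to some $\F^\pm(y,\cdot)$. We choose the subsequence for $y=0$. By Step i), the convergence then holds for every $y$, and the matrix $\F=(\F^+,\F^-)$ solves \eqref{Dirac}.

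The diagonal factor in $\F_k^\pm$ commutes with $\cC$. Thus \eqref{scat-rel} gives, for real $\zeta$,
\[
|T|^2\,(T\F_k^-)=T\,\cC(T\F_k^+)+\overline TR\,(T\F_k^+),
\]
and here we can pass to the weak limit. For every $y$ we arrive at
\begin{equation}\label{limit}
\E^{\mp\I\Theta}\F^\pm\in{\mathcal H}^2,\qquad\det\F=1/T_0,\qquad T_0\F^-=\cC\F^++R_0\F^+\quad\text{a.e. on }\R.
\end{equation}
Moreover, by \eqref{rsmall} the ratio of the second to the first component of $\F^+(y,\I\Lambda)$ tends to zero as $\Lambda\to\infty$.
\smallskip\\
{\it Step iii)} Let $\G=(\G^+,\G^-)$ be the model solution from Lemma~\ref{model}, and set
\[
{\bf H}(y,\zeta)=\F(y,\zeta)\G(\omega)^{-1}.
\]
By \eqref{Theta}, the columns $\E^{\mp\I\Theta}\G^\pm(\omega)$ are bounded for $\zeta\in\C_+$, and $\det\G=1/T_0$. Hence the entries of ${\bf H}(y,\cdot)$ belong to ${\mathcal H}^2$, and $\det{\bf H}=1$. The last relation in \eqref{limit} and its image under $\cC$ show that $(\cC\F^+,\cC\F^-)=\F S$ on $\R$, where the matrix $S$ depends only on $T_0$ and $R_0$. The same holds for $\G$. Consequently,
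\[
H_{22}=\overline{H_{11}},\qquad H_{12}=\overline{H_{21}}\qquad\text{a.e. on }\R.
\]
A function in ${\mathcal H}^2$ whose conjugate boundary values also come from ${\mathcal H}^2$ is constant. So ${\bf H}$ does not depend on $\zeta$. Comparing the ratios of the components of $\F^+$ and $\G^+$ as $\zeta\to\I\infty$, we find $H_{21}=0$. Therefore
\[
\F(y,\zeta)=\diag\big(\E^{\I\gamma(y)},\E^{-\I\gamma(y)}\big)\,\G(\omega)
\]
with a real $\gamma$, which can be chosen absolutely continuous by \eqref{Dirac}. Now \eqref{modelODE} and $\partial_y\omega=-\sqrt{2/s}$ give
\[
(\partial_y\F)\F^{-1}=\begin{pmatrix}\I(\gamma'+\zeta-y/s)&-\sqrt{2\nu_0/s}\;\E^{2\I\gamma}\\-\sqrt{2\nu_0/s}\;\E^{-2\I\gamma}&-\I(\gamma'+\zeta-y/s)\end{pmatrix}.
\]
Comparison with \eqref{Dirac} yields $\gamma'=y/s$ and $V=-\sqrt{2\nu_0/s}\;\E^{-2\I\gamma}$.
\end{proof}

We apply this to the local energy and to the Fourier transform of the part of $w$ inside the sound cone. Let $w^{in}_j=w_j$ for $|j|\le2t$ and $w^{in}_j=0$ otherwise. Fix an even $\chi\in C_c^\infty(\R)$ with $\chi\ge0$ and $\int\chi=1$, and set
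\begin{gather*}
E_{t,L}(\theta)=\frac t{2L}\int_{-L}^Le_{n_t(\theta)+\lfloor y\sqrt t\rfloor}(t)\,dy,\\
\Psi_t(\theta)=\E^{2\I t\sin\theta}\,\widehat{w^{in}}(t,\theta),\qquad
\tilde\Psi_t(\theta)=\int\Psi_t(\theta+\zeta/\sqrt t)\chi(\zeta)\,d\zeta.
\end{gather*}

\begin{lemma}\label{locen}
(i) For every $L\ge1$ we have $\liminf_kE_{t_k,L}(\theta_0)\ge4\nu_0s$.\\
(ii) If $E_{t_k,L}(\theta_0)\to4\nu_0s$ for all integers $L\ge1$, then $|\tilde\Psi_{t_k}(\theta_0)|\to\rho(\theta_0)$.
\end{lemma}

\begin{proof}
It suffices to prove both claims along a subsequence of any given subsequence.
\smallskip\\
(i) Let $\xi_k(y)=\E^{2\I\Phi_n(\theta_0)}$. By \eqref{loc}, the total variation of $\Delta_n(\theta_0)$ is bounded on bounded intervals of $y$. Since $\E^{2\I\theta_0}\ne1$ and $\E^{4\I\theta_0}\ne1$, summation by parts shows that $\xi_k$ and $\xi_k^2$ tend to zero weakly. We may assume that ${\bf w}_k\rightharpoonup{\bf d}$ and $\xi_k{\bf w}_k\rightharpoonup{\bf g}=(g_1,g_2)$ in $L^2_{loc}$. Expanding the square, we get
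\[
0\le\int_{-L}^L\big|{\bf w}_k-{\bf d}-2\re(\overline{\xi_k}{\bf g})\big|^2dy=\int_{-L}^L\big(|{\bf w}_k|^2-|{\bf d}|^2-2|{\bf g}|^2\big)dy+o(1).
\]
By Proposition~\ref{local}, $2|{\bf g}|^2\ge|g_1+\E^{\I\theta_0}g_2|^2=4s^2|V_0|^2=8\nu_0s$. By \eqref{loc}, $\eps_n\to0$ uniformly for $|y|\le L$, so that $te_n=(\frac12+o(1))|{\bf w}_k|^2$. Hence
\begin{equation}\label{Bessel}
\liminf_kE_{t_k,L}(\theta_0)\ge4\nu_0s+\frac1{4L}\int_{-L}^L|{\bf d}|^2dy.
\end{equation}
(ii) Now \eqref{Bessel} forces ${\bf d}=0$. Therefore $\Delta_n(\theta_0)-\Delta_{n_t}(\theta_0)\to0$ locally uniformly in $y$. We have
\[
\tilde\Psi_t(\theta_0)=\sum_{|j|\le2t}w_j\E^{\I(j\theta_0+2ts)}\,\cK_t\Big(\frac{j/2+t\cos\theta_0}{\sqrt t}\Big),
\]
where, by Taylor's formula, $\cK_t$ converges in the Schwartz space to $\cK(y)=\int\E^{2\I y\zeta-\I s\zeta^2}\chi(\zeta)\,d\zeta$. The tails of the sum are uniformly small by \eqref{loc}. Thus
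\[
|\tilde\Psi_t(\theta_0)|=2s\Big|\int V_k(y)\cK(y)\,dy\Big|+o(1)\to2s|V_0|\,\Big|\int\E^{-\I y^2/s}\cK(y)\,dy\Big|.
\]
By Fresnel's formula the last integral has modulus $\sqrt{\pi s}$. Finally, $2s|V_0|\sqrt{\pi s}=\rho(\theta_0)$.
\end{proof}

\section{Soliton resolution}

We first locate the eigenvalues. Let $\varphi^l(t)$ be a normalized eigenvector of $J(t)$ for $\lambda_l$, chosen such that $\dot\varphi^l=P\varphi^l$. Let $n^l(t)$ be a site at which $|\varphi^l_n(t)|$ is maximal.

\begin{lemma}\label{eig}
For each $l$ we have $\inf_t\Vert\varphi^l(t)\Vert_{\ell^\infty}>0$ and $n^l(t)=c(\lambda_l)t+o(\sqrt t)$.
\end{lemma}

\begin{proof}
We omit the index $l$. If $J_0$ is the operator with $w=0$, then
\[
|\lambda|-2\le\Vert(J_0-\lambda)\varphi\Vert_{\ell^2}=\Vert(J-J_0)\varphi\Vert_{\ell^2}\le C\Vert\varphi\Vert_{\ell^\infty}.
\]
Take $\theta=\I\kappa$ if $\lambda>2$ and $\theta=\pi+\I\kappa$ if $\lambda<-2$. At $t=0$, $\varphi$ is a multiple of both $\psi^+$ and $\psi^-$. By \eqref{Jost-est} the two factors do not depend on $t$, and hence $|\varphi_n(t)|\le C\E^{-|\im\Phi_n|}$. So $\im\Phi_n$ is bounded at $n=n^l(t)$. But
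\[
\im\Phi_n=\kappa(n-ct)+O(|p_{2n-1}|+|p_{2n}|)=\kappa(n-ct)+o(\sqrt t)+O(|n-ct|^{1/2})
\]
by \eqref{p1} and Lemma~\ref{prim}. This proves the claim.
\end{proof}

\begin{theorem}\label{main}
Let $w(0)\in\ell^2$. Then there are $x_l(t)$, $N(t)$, and $v(t)$ such that the asymptotics \eqref{res}--\eqref{dist} hold.
\end{theorem}

\begin{proof}
{\it Step i)} By Lemma~\ref{locen}\,(i), for all $K$, $L$, and regular $\theta$,
\[
\big(4\nu(\theta)\sin\theta-E_{t,L}(\theta)\big)_+{\bf 1}_{\{M_t(\theta)\le K\}}\to0,\qquad t\to\infty.
\]
Together with \eqref{HL} and dominated convergence this gives
\begin{equation}\label{lower}
\int_0^\pi\big(4\nu(\theta)\sin\theta-E_{t,L}(\theta)\big)_+\sin\theta\,d\theta\to0.
\end{equation}
Let $\Omega_L=\{n:|n|\le t+L\sqrt t+2\}$. The substitution $\theta\mapsto-t\cos\theta$ shows that
\begin{equation}\label{avg}
\int_0^\pi E_{t,L}(\theta)\sin\theta\,d\theta\le\sum_{n\in\Omega_L}e_n(t).
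\end{equation}
The same substitution on compact subintervals, combined with \eqref{lower}, gives
\begin{equation}\label{lower2}
\liminf_{t\to\infty}\sum_{c't\le n\le c''t}e_n(t)\ge4\int_{c'\le-\cos\theta\le c''}\nu\sin^2\theta\,d\theta,\qquad-1\le c'<c''\le1.
\end{equation}
{\it Step ii)} Any sequence of times tending to infinity has a subsequence along which, for every $l$, the translates $w_{\cdot+2n^l(t)}(t)$ and $\varphi^l_{\cdot+n^l(t)}(t)$ converge pointwise. Denote the first limit by $w^l\in\ell^2$. By Lemma~\ref{eig} the second limit is nonzero, so $\lambda_l$ is an eigenvalue of $J(w^l)$. Thus $\cE(w^l)\ge\cE_{\kappa_l}$. The velocities $c(\lambda_l)$ are distinct and have modulus greater than one. Hence, along the subsequence,
\[
\limsup\sum_{n\in\Omega_L}e_n(t)+\sum_l\cE(w^l)\le\cE(w)=\cE_{ac}+\sum_l\cE_{\kappa_l}
\]
by Fatou's lemma and Lemma~\ref{sumrule}. By \eqref{lower2} the first term is at least $\cE_{ac}$. Therefore $\cE(w^l)=\cE_{\kappa_l}$ for all $l$, and each $w^l$ is a soliton by Lemma~\ref{var}. Since the sequence of times was arbitrary, we also obtain
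\begin{equation}\label{total}
\sum_{n\in\Omega_L}e_n(t)\to\cE_{ac},\qquad t\to\infty.
\end{equation}
By \eqref{lower2} and \eqref{total}, the measures $\sum_{n\in\Omega_L}e_n(t)\delta_{n/t}$ converge weakly to the image of $4\nu\sin^2\theta\,d\theta$ under $\theta\mapsto-\cos\theta$. This limit has no atoms. Hence \eqref{dist} holds, and even $\max_{\Omega_L}e_n(t)\to0$. It follows that
\begin{equation}\label{norm}
\Vert w^{in}(t)\Vert_{\ell^2}^2\to2\cE_{ac}=\frac1\pi\int_0^\pi\rho^2d\theta.
\end{equation}
{\it Step iii)} Choose $x_l(t)\in\R$ which minimizes
\[
\sum_j2^{-|j-2n^l(t)|}\,|w_j(t)-s_j(\lambda_l,x)|
\]
up to an error $1/t$. By Step ii) this quantity tends to zero. As no limit $w^l$ vanishes, $x_l(t)-n^l(t)$ stays bounded. So $x_l(t)=c(\lambda_l)t+o(\sqrt t)$, and $w(t)-\s(\lambda_l,x_l(t))\to0$ on each window $|n-x_l(t)|\le L$. Fix $N$. For large $L$, the windows with $l\le N$ asymptotically carry all but an arbitrarily small part of the energy $\sum_{l\le N}\cE_{\kappa_l}$, and the tails of the solitons outside these windows are small in $\ell^2$. The cone carries the energy $\cE_{ac}$. Applying Lemma~\ref{sumrule} to the remaining sites and letting $L\to\infty$, we get
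\begin{equation}\label{outer}
\limsup_{t\to\infty}\Big\Vert w(t)-w^{in}(t)-\sum_{l\le N}\s(\lambda_l,x_l(t))\Big\Vert_{\ell^2}^2\le C\sum_{l>N}\cE_{\kappa_l}.
\end{equation}
The right-hand side tends to zero as $N\to\infty$. Hence the norm tends to zero for $N=N(t)$ as described after \eqref{res}.
\smallskip\\
{\it Step iv)} It remains to treat $w^{in}$. By \eqref{lower}, \eqref{avg}, and \eqref{total}, we have $E_{t,L}\to4\nu\sin\theta$ in $L^1(\sin\theta\,d\theta)$. So any sequence of times has a subsequence along which this convergence holds almost everywhere for all integers $L$. Then Lemma~\ref{locen}\,(ii) and \eqref{HL} show that $|\tilde\Psi_t|\to\rho$ in measure on $(0,\pi)$.

Let $\tilde v(t)=U_0(-t)w^{in}(t)$. This is a real sequence with Fourier transform $\Psi_t$. The coefficients of $\tilde\Psi_t$ are $\tilde v_j\hat\chi(j/\sqrt t)$, where $\hat\chi(\tau)=\int\E^{\I\tau\zeta}\chi(\zeta)\,d\zeta$. Fatou's lemma and \eqref{norm} give
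\[
\liminf\sum_j\tilde v_j^2\,\hat\chi(j/\sqrt t)^2\ge\frac1\pi\int_0^\pi\rho^2d\theta=\lim\sum_j\tilde v_j^2.
\]
We have $|\hat\chi|\le1$ and $\sup_{|\tau|\ge\delta}|\hat\chi(\tau)|<1$ for each $\delta>0$. Therefore
\[
\sum_{|j|\ge\delta\sqrt t}\tilde v_j(t)^2\to0.
\]
Since $\hat\chi(0)=1$, this implies $\Vert\Psi_t-\tilde\Psi_t\Vert_{L^2}\to0$. Thus $|\Psi_t|\to\rho$ in measure. By \eqref{norm} the norms converge as well, so that
\begin{equation}\label{ampl}
|\Psi_t|\to\rho\quad\text{in }L^2(0,\pi).
\end{equation}
Define $\hat v(t,\theta)=\rho(|\theta|)\Psi_t(\theta)/|\Psi_t(\theta)|$, with the quotient set to one where $\Psi_t=0$. Then $v(t)$ is real and $\Vert v(t)-\tilde v(t)\Vert_{\ell^2}\to0$. Together with Step iii) this proves \eqref{res} and \eqref{res2}.
\end{proof}

\section{The Kac--van Moerbeke lattice}

Equation \eqref{KvM} conserves $\cE'(u)=\sum_j(\E^{u_j}-1-u_j)$ and is globally solvable in $\ell^2$. A direct calculation shows that the Miura map (cf.\ \cite{GHSZ})
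\[
(\cM u)_{2n}=\E^{u_{2n}}+\E^{u_{2n+1}}-2,\qquad(\cM u)_{2n+1}=u_{2n+1}+u_{2n+2}
\]
takes solutions of \eqref{KvM} to solutions of \eqref{Toda}. The Jacobi operator $J$ of $w=\cM u$ is the restriction of $\D^2-2$ to the odd sites. We use its data $\nu$ and $\lambda_l$; note that now all $\lambda_l>2$. The solitons $\s'(\lambda,x)$ of \eqref{KvM} are given by
\[
\E^{s_j'}=1+\frac{\sinh\kappa\,\sinh(\kappa/2)}{\cosh\kappa(\frac j2-1-x)\,\cosh\kappa(\frac{j-1}2-x)},
\]
and they satisfy $\cM\s'(\lambda,x)=\s(\lambda,x)$.

\begin{theorem}\label{KvMthm}
Let $u$ be a solution of \eqref{KvM} with $u(0)\in\ell^2$. Then \eqref{res} and \eqref{res2} hold with $w$, $\s$, and $\rho$ replaced by $u$, $\s'$, and $\rho'(\theta)=2\sin(\theta/2)\sqrt{2\pi\nu(\theta)}$.
\end{theorem}

\begin{proof}
{\it Step i)} We apply Lemma~\ref{sumrule} to the Jacobi operator $\D$, whose energy is $\cE'(u)$. Its eigenvalues outside $[-2,2]$ are $\pm2\cosh(\kappa_l/2)$. Weyl solutions of $\D$ with spectral parameter $2\cos\vartheta$ restrict to Weyl solutions of $J$ with parameter $2\cos2\vartheta$, and all Wronskians get multiplied by $2\cos\vartheta$. The fraction in \eqref{nu} equals
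\[
|W(\psi^+,\overline{\psi^+})\,W(\psi^-,\overline{\psi^-})|\,/\,|W(\psi^+,\psi^-)|^2
\]
for any normalization of $\psi^\pm$. Hence the function \eqref{nu} of $\D$ takes the value $\nu(2\vartheta)$ at $\vartheta$ and at $\pi-\vartheta$, for $0<\vartheta<\pi/2$. This gives
\begin{equation}\label{sum2}
\cE'(u)=\frac1{2\pi}\int_0^\pi\rho'(\theta)^2d\theta+\sum_l2(\sinh\kappa_l-\kappa_l).
\end{equation}
In particular, $\cE'(\s'(\lambda,x))=2(\sinh\kappa-\kappa)$.
\smallskip\\
{\it Step ii)} We claim that $\cM u=\cM\tilde u$ with $u\in\ell^2$ and $\tilde u\in\ell^1$ implies $u=\tilde u$. Indeed, the differences $d_n=\E^{u_{2n}}-\E^{\tilde u_{2n}}$ satisfy $d_{n+1}=d_n\E^{u_{2n+2}-\tilde u_{2n+1}}$, so they all have the same sign. If they are positive, then $d_{n+1}\ge d_n\E^{\tilde u_{2n+2}-\tilde u_{2n+1}}$, and $d_n$ cannot tend to zero as $n\to+\infty$. If they are negative, then $|d_{n+1}|\le|d_n|\E^{\tilde u_{2n+2}-\tilde u_{2n+1}}$, and $d_n$ cannot tend to zero as $n\to-\infty$. Hence $d=0$ and $u=\tilde u$.
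\smallskip\\
{\it Step iii)} Apply Theorem~\ref{main} to $w=\cM u$, and apply Step ii) to pointwise limits of translates of $u(t)$. We find that $u(t)-\s'(\lambda_l,x_l(t))\to0$ on each window $|j-2x_l(t)|\le L$, and that $u_j(t)\to0$ uniformly for $|j|\le2t+2$. Let $u^{in}$ be the restriction of $u$ to $|j|\le2t$. Then $w^{in}_j=u_j^{in}+u_{j+1}^{in}$ up to an error which tends to zero in $\ell^2$. Thus $\Psi_t'=\E^{2\I t\sin\theta}\widehat{u^{in}}$ satisfies
\begin{equation}\label{mult}
\Vert(1+\E^{-\I\theta})\Psi_t'-\Psi_t\Vert_{L^2}\to0.
\end{equation}
By \eqref{ampl}, $|\Psi_t'|\to\rho'$ in measure on $(0,\pi)$. Fatou's lemma shows that $\liminf\cE'(u^{in})$ is at least the integral term in \eqref{sum2}. The windows account for the sum in \eqref{sum2}. As before, it follows that $|\Psi_t'|\to\rho'$ in $L^2(0,\pi)$ and that the analogue of \eqref{outer} holds.

Finally, by \eqref{mult} and the $L^2$ convergence of $|\Psi'_t|$, for large $t$ we can approximate $\Psi_t'$ in $L^2$ to any prescribed accuracy by $g\Psi_t$, where $g$ is a fixed smooth periodic function equal to $(1+\E^{-\I\theta})^{-1}$ outside a small neighborhood of $\pi$ and bounded in modulus by it. So the Fourier coefficients of $\Psi_t'$ are also concentrated on $|j|<\delta\sqrt t$. Now define $v(t)$ from $\Psi_t'$ and $\rho'$ as in the proof of Theorem~\ref{main}.
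\end{proof}

\appendix

\section{The calculation of the model solution}

The following is the classical parabolic cylinder model \cite{Its,DZ} in our normalization.

\begin{lemma}\label{model}
Let $|T_0|=\E^{-\pi\nu_0}$ and $|T_0|^2+|R_0|^2=1$. Then the system
\begin{equation}\label{modelODE}
\G'(\omega)=\begin{pmatrix}-\I\omega/2&\sqrt{\nu_0}\\\sqrt{\nu_0}&\I\omega/2\end{pmatrix}\G(\omega)
\end{equation}
has an entire matrix solution $\G=(\G^+,\G^-)$ with $\det\G=1/T_0$ and the following properties:\\
(i) $\E^{\pm\I\omega^2/4}\G^\pm(\omega)$ is bounded for $\im\omega\ge0$;\\
(ii) $T_0\G^-=\cC\G^++R_0\G^+$ on $\R$;\\
(iii) $G_2^+/G_1^+\to0$ as $\omega\to\infty$ with $\arg\omega\to\pi/2$.
\end{lemma}

\begin{proof}
Let $D_a$ be the parabolic cylinder function and $\tau=\E^{-3\pi\I/4}\omega$, so that $\tau^2=\I\omega^2$. Put
\[
\G^+(\omega)=\E^{\pi\nu_0/4}\big(D_{\I\nu_0}(\tau),\ \E^{-\pi\I/4}\sqrt{\nu_0}\,D_{\I\nu_0-1}(\tau)\big),\qquad
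\G^-(\omega)=\big(-\overline{G_2^+(-\bar\omega)},\ \overline{G_1^+(-\bar\omega)}\big).
\]
The recurrences $D_a'=-\frac\tau2D_a+aD_{a-1}$ and $D_{a-1}'=\frac\tau2D_{a-1}-D_a$ show that $\G^+$ solves \eqref{modelODE}. By symmetry, so does $\G^-$.

For $\im\omega\ge0$ we have $-3\pi/4\le\arg\tau\le\pi/4$. By \cite[Sections 16.5 and 16.52]{WW},
\[
\E^{\tau^2/4}D_a(\tau)=\tau^a(1+O(\tau^{-2})),\qquad-\pi/2\le\arg\tau\le\pi/4.
\]
For $-3\pi/4\le\arg\tau\le-\pi/2$ there is an additional term $O(\tau^{-a-1}\E^{\tau^2/2})$, and in this sector $\re\tau^2\le0$. This proves (i) and (iii).

The determinant of $\G$ is constant, and letting $\omega\to\I\infty$ we find that it equals $\E^{\pi\nu_0}$. The flux $|G_1^+|^2-|G_2^+|^2$ is constant on $\R$, and letting $\omega\to-\infty$ we find that it equals $1$. So the flux of $\G^-$ is $-1$. As in Lemma~\ref{scat}, we obtain $\E^{-\pi\nu_0}\G^-=\cC\G^++R_1\G^+$ on $\R$ with a constant $R_1$ such that $|R_1|=|R_0|$. Multiplying $\G^+$ and $\G^-$ by unimodular constants $c_1$ and $c_2$ replaces $(\E^{-\pi\nu_0},R_1)$ by $(\overline{c_1c_2}\,\E^{-\pi\nu_0},\bar c_1^{\,2}R_1)$. A suitable choice gives $(T_0,R_0)$.
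\end{proof}

\end{document}
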